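\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fT}{\mathfrak T}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fE}{\mathfrak E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Maximal singular integrals without doubling]{A characterization of two weight norm inequalities for maximal singular integrals without doubling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
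Let $\sigma$ and $\omega$ be locally finite positive Borel measures on $\R$ with no common point masses, and let $1<p<\infty$. Let $T$ be the Hilbert transform $H$, its centered maximal truncation $H_\flat$, or its noncentered maximal truncation $H_\natural$. We prove that $T(\cdot\,\sigma)$ maps $L^p(\sigma)$ to $L^p(\omega)$ if and only if the two weight $A_p$ condition holds and
\[
\int_Q|T(\chi_E\sigma)|^p\,d\omega\le C\sigma(Q),\qquad \int_Q|H(\chi_E\omega)|^{p'}d\sigma\le C\omega(Q)
\]
for all intervals $Q$ and compact sets $E\subset Q$. Lacey, Sawyer and Uriarte-Tuero characterized the inequality for $H_\natural$ when $\sigma$ is doubling, using stronger conditions. For $H_\natural$ and $p\ge2$ we also reduce the forward testing condition to $E=Q$, which gives a $T1$ theorem when $p=2$. Finally, we remove the doubling hypothesis from their theorem on maximal singular integrals in $\R^n$.
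\end{abstract}

\maketitle

\section{Introduction}

Sawyer \cite{Saw1,Saw2} showed that two weight inequalities for the maximal function and for fractional and Poisson integrals are decided by testing on cubes. Lacey, Sawyer and Uriarte-Tuero \cite{LSU} carried this program over to maximal singular integrals for all $1<p<\infty$. Their strong-type theorems require one measure to be doubling, and they suggested that this might be an artifact of the method. We show that it is. Our argument also applies to the centered maximal Hilbert transform and to the Hilbert transform itself.

We begin with the line. Fix smooth monotone functions $\zeta,\eta$, with $\zeta=0$ on $(-\infty,\frac12]$, $\zeta=1$ on $[1,\infty)$, $\eta=1$ on $(-\infty,1]$ and $\eta=0$ on $[2,\infty)$. Put
\[
H_{\varepsilon_1,\varepsilon_2,R}\nu(x)=\int\Big\{\zeta\Big(\frac{x-y}{\varepsilon_1}\Big)+\zeta\Big(\frac{y-x}{\varepsilon_2}\Big)\Big\}\eta\Big(\frac{|x-y|}{R}\Big)\frac{d\nu(y)}{x-y}
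\]
and $H_{\varepsilon,R}=H_{\varepsilon,\varepsilon,R}$. The maximal operators of \cite{LSU} are
\[
H_\flat\nu=\sup_{0<\varepsilon<R}|H_{\varepsilon,R}\nu|,\qquad
H_\natural\nu=\sup_{0<\varepsilon_i<R,\ \frac14\le\varepsilon_1/\varepsilon_2\le4}|H_{\varepsilon_1,\varepsilon_2,R}\nu| .
\]
An inequality for $H$ means the same inequality for $H_{\varepsilon,R}$, uniformly in $0<\varepsilon<R$. Throughout, $\sigma$ and $\omega$ are locally finite positive Borel measures, and
\[
A_p=\sup_Q|Q|^{-1}\sigma(Q)^{1/p'}\omega(Q)^{1/p}.
\]

\begin{theorem}\label{main}
Suppose that $\sigma$ and $\omega$ have no common point masses, that $1<p<\infty$, and that $T$ is one of $H$, $H_\flat$, $H_\natural$. Then
\begin{equation}\label{norm}
\|T(f\sigma)\|_{L^p(\omega)}\le\fN\|f\|_{L^p(\sigma)},\qquad f\in L^p(\sigma),
\end{equation}
holds if and only if $A_p<\infty$ and, for all intervals $Q$ and compact $E\subset Q$,
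\begin{align}
\int_Q|T(\chi_E\sigma)|^p\,d\omega&\le C_1^p\,\sigma(Q),\label{forward}\\
\int_Q|H(\chi_E\omega)|^{p'}d\sigma&\le C_2^{p'}\omega(Q).\label{backward}
\end{align}
The best constants satisfy $\fN\approx A_p+C_1+C_2$.
\end{theorem}

The theorem of \cite{LSU} concerns $T=H_\natural$ and doubling $\sigma$. Besides \eqref{forward}, it requires a two-tailed $A_p$ condition, a Poisson condition if $p>2$, and the dual condition
\begin{equation}\label{dtc}
\int_QH_\natural(\chi_Qf\sigma)\,d\omega\le C\,\|\chi_Qf\|_{L^p(\sigma)}\,\omega(Q)^{1/p'} .
\end{equation}
By duality, \eqref{dtc} implies \eqref{backward}, in which no maximal operator appears. It was asked in \cite{LSU} whether the Poisson condition can be omitted. In fact it follows from $A_p<\infty$ alone (Remark \ref{poissonremark}).

\begin{corollary}\label{weakstrong}
For $\sigma,\omega,p$ as above, $H$ satisfies \eqref{norm} if and only if $H(\cdot\,\sigma)$ maps $L^p(\sigma)$ to $L^{p,\infty}(\omega)$ and $H(\cdot\,\omega)$ maps $L^{p'}(\omega)$ to $L^{p',\infty}(\sigma)$.
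\end{corollary}

Another problem posed in \cite{LSU} is whether one can dispense with the sets $E$. For $p\ge2$ we show that it is enough to assume
\begin{equation}\label{Qtest}
\int_QH_\natural(\chi_Q\sigma)^p\,d\omega\le C\sigma(Q)\qquad\text{for all intervals }Q.
\end{equation}

\begin{theorem}\label{T1}
Suppose that $\sigma$ and $\omega$ have no common point masses and that $2\le p<\infty$. The following are equivalent.
\begin{enumerate}
\item $H_\natural$ satisfies \eqref{norm}.
\item Conditions \eqref{Qtest} and \eqref{dtc} hold.
\item Condition \eqref{Qtest} holds and $H$ satisfies \eqref{norm}.
\end{enumerate}
If $p=2$, they are also equivalent to the following statement.
\begin{enumerate}
\item[(4)] Condition \eqref{Qtest} holds and, for all intervals $Q$,
\[
\int_Q|H(\chi_Q\omega)|^2d\sigma\le C\omega(Q),\qquad \mathsf P(Q,\sigma)\mathsf P(Q,\omega)\le C,
\]
where $\mathsf P(Q,\nu)=\int|Q|\,(|Q|+\dist(y,Q))^{-2}d\nu(y)$.
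\end{enumerate}
\end{theorem}

We compare these results with work done since \cite{LSU}. For $T=H$ and $p=2$, a characterization by testing on sets $E\subset Q$ is due to Lacey, Sawyer, Shen and Uriarte-Tuero; see the account in \cite{Saw3}. It was superseded by the proof of the Nazarov--Treil--Volberg conjecture in \cite{LSSU,Lac}, where $E=Q$ suffices, and Hyt\"onen \cite{Hyt} then allowed common point masses.

For $p\ne2$, testing $H$ with $E=Q$ is not enough \cite{ALSU}. Hyt\"onen and Vuorinen \cite{HV} conjectured a characterization by quadratic testing conditions. Sawyer and Wick \cite{SW} proved a version of it for $\frac43<p<4$, under additional extended energy conditions. Theorem \ref{main} uses different testing conditions, and has no side condition and no restriction on $p$.

For maximal truncations we know of no earlier strong-type characterization without doubling, even for $p=2$. In the dyadic model \cite{LSUdyadic}, the nondoubling theorem uses a further condition that was not shown to be necessary.

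We do not prove the conjecture of \cite{HV}. Nor do we treat common point masses, sharp cutoffs in $H_\flat$, or Theorem \ref{T1} for $p<2$.

\subsection{Singular integrals in $\R^n$}

Let $|x|$ be the maximum norm on $\R^n$. Cubes have sides parallel to the axes, and in the proofs they are half open. A cube $Q$ has center $x_Q$ and side length $\ell(Q)$. We consider kernels with
\begin{equation}\label{kernel}
\begin{gathered}
|K(x,y)|\le C|x-y|^{-n},\\
|K(x,y)-K(x',y)|+|K(y,x)-K(y,x')|\le C\,\delta\Big(\frac{|x-x'|}{|x-y|}\Big)|x-y|^{-n}
\end{gathered}
\end{equation}
for $|x-x'|\le\frac12|x-y|$, where $\delta$ is nondecreasing and $\int_0^1\delta(t)\frac{dt}t<\infty$. (In \cite{LSU} only smoothness in $x$ is displayed, but the strong-type proof uses both variables.)

Let $\Psi$ be a countable family of smooth functions $\psi:\R^n\to[0,1]$, each vanishing near $0$ and near infinity, with $|\nabla\psi(z)|\le C/|z|$ uniformly. Define
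\[
T_\Psi\nu(x)=\sup_{\psi\in\Psi}\Big|\int K(x,y)\psi(x-y)\,d\nu(y)\Big| .
\]
This covers the centered and noncentered maximal singular integrals $T_\flat$ and $T_\natural$ of \cite{LSU}. It also covers a single truncation. Let $\fN$ be the best constant in \eqref{norm} for $T_\Psi$, and let $\fT,\fT_*$ be the best constants in
\begin{align*}
\|\chi_QT_\Psi(h\sigma)\|_{L^p(\omega)}&\le\fT\,\sigma(Q)^{1/p},\qquad |h|\le\chi_Q,\\
\int_QT_\Psi(\chi_Qf\sigma)\,d\omega&\le\fT_*\|\chi_Qf\|_{L^p(\sigma)}\,\omega(Q)^{1/p'}.
\end{align*}
Both are at most $\fN$. Let $\cM$ be the Hardy--Littlewood maximal operator, and let $\fM$ be the norm of $\cM(\cdot\,\sigma)$ from $L^p(\sigma)$ to $L^p(\omega)$. Put
\[
\rho(W)=\inf_z\int_W|x-z|^pd\omega(x),\qquad \Pi(W,\nu)=\int\frac{d\nu(y)}{(\ell(W)+|y-x_W|)^{n+1}} .
\]
The energy constant $\fE$ is the best constant in
\begin{equation}\label{energy}
\sum_i\rho(W_i)\,\Pi(W_i,\chi_Q\sigma)^p\le\fE^p\sigma(Q),
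\end{equation}
taken over all cubes $Q$ and pairwise disjoint cubes $W_i\subset Q$. This is the $L^p$ form of the energy condition of \cite{LSUenergy}. The constants $\fM_*$ and $\fE_*$ are obtained by interchanging $(\sigma,p)$ and $(\omega,p')$.

\begin{theorem}\label{general}
Let $\sigma,\omega$ be locally finite positive Borel measures on $\R^n$, let $1<p<\infty$, and let $K$ satisfy \eqref{kernel}.
\begin{enumerate}
\item We have $\fN\lesssim\fT+\fT_*+\fM+\fM_*$.
\item If $\delta(t)=t$, then $\fN\lesssim\fT+\fT_*+A_p+\fE+\fE_*$.
\end{enumerate}
The implied constants depend only on $n$, $p$, $\delta$ and the constants $C$ above.
\end{theorem}

Part (1) is the general strong-type theorem of \cite{LSU} with the doubling hypothesis deleted. Part (2) needs no maximal function bound. For $p=2$ and linear operators, a $T1$ theorem under energy side conditions is in \cite{SSU}.

\section{Overview of the Proofs and General Tools}

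We do not use the good-$\lambda$ method of \cite{LSU}. We regard $T_\Psi$ as a linear operator with values in $\ell^\infty$, and follow the random grid scheme of Nazarov, Treil and Volberg \cite{NTV}. In that scheme we replace Haar expansions by atomic expansions which converge absolutely in $L^p$. H\"older's inequality can then do the work of orthogonality, and the geometry of $\ell^\infty$ plays no role.

The hardest term is a tail, which corresponds to the functional energy of \cite{LSSU}. For $p=2$ it is estimated there by the two weight Poisson inequality. We estimate it for every $p$ by combining \eqref{energy} with a weak-type inequality that needs only $A_p$.

\subsection{Linearization}\label{linear}

By monotone convergence we may assume that $\Psi$ is finite. Then $T_\Psi\nu=|T\nu|$, where $T$ is the linear operator with the $\ell^\infty(\Psi)$-valued kernel $(K(x,y)\psi(x-y))_{\psi\in\Psi}$. This kernel satisfies \eqref{kernel} with modulus $\delta(t)+t$.

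It therefore suffices to prove Theorem \ref{general} in the following setting. The spaces $Y,Z$ are finite dimensional real normed spaces. The kernel $K$ takes values in the linear maps from $Y$ to $Z$, satisfies \eqref{kernel}, is bounded, and vanishes for $|x-y|>L$. No estimate may depend on $Y$, $Z$, $L$ or $\sup|K|$.

The adjoint $T^*$ is of the same type. By duality, $\fT_*$ is the constant $\fT$ of $T^*$ with $(\sigma,p)$ and $(\omega,p')$ interchanged, so the hypotheses are symmetric. Since $A_p\lesssim\fM$, we may assume $A_p<\infty$. Tiling by cubes of side $L$ then shows that $\fN<\infty$.

We write $\|\cdot\|_p$ and $\|\cdot\|_{p'}$ for the norms of $L^p(\sigma)$ and $L^{p'}(\omega)$. The pairing of $Z$-valued and $Z^*$-valued functions with respect to $\omega$ is $\langle\cdot,\cdot\rangle$.

Suppose that $b$ is supported in a cube $J$, that $\int b\,d\omega=0$, and that $\nu$ is carried by $\{y:\dist(y,J)\ge2\ell(J)\}$. Summing \eqref{kernel} over annuli gives
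\begin{equation}\label{tailM}
|\langle T\nu,b\rangle|\lesssim\int|b|\,\cM\nu\,d\omega .
\end{equation}
If $\delta(t)=t$, then the Lipschitz constant of $T\nu$ on $\overline J$ satisfies
\begin{equation}\label{tailLip}
\operatorname{Lip}_{\overline J}(T\nu)\lesssim\int|x_J-y|^{-n-1}d|\nu|(y).
\end{equation}

\subsection{Random grids}

Let $\xi,\xi'$ be independent and uniformly distributed in $[0,L)^n$. Let $\cD$ consist of the cubes $\xi+2^{-j}L(k+[0,1)^n)$ with $j\ge0$, $k\in\mathbb Z^n$, and define $\cD'$ in the same way from $\xi'$. Cubes of side $L$ are \emph{top} cubes. Every other cube $P$ has a parent $\widehat P$.

Put $\gamma=\frac1{2(n+1)}$ and let $r\ge2$ be an integer. As in \cite{NTV}, a cube $J\in\cD'$ is \emph{good} if
\[
\dist(J,\partial P)\ge\ell(J)^\gamma\ell(P)^{1-\gamma}\quad\text{for all }P\in\cD\text{ with }\ell(P)\ge2^r\ell(J),
\]
and \emph{bad} otherwise. Good cubes of $\cD$ are defined symmetrically. For fixed $\xi'$, the probability that $J$ is bad is $\lesssim\sum_{k\ge r}2^{-k\gamma}\lesssim2^{-r\gamma}$.

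We write $J\Subset P$ if $J\subset P$ and $\ell(J)\le2^{-r}\ell(P)$. If $J$ is good and $J\Subset P$, then $\dist(J,P^c)\ge2\ell(J)$.

\subsection{An atomic decomposition}

The next lemma replaces the Calder\'on--Zygmund decompositions for which \cite{LSU} needed doubling. It combines the Davis decomposition \cite{Dav} with the usual atomic decomposition of predictably bounded martingales \cite{Wei}. A related device for nondoubling measures appears in \cite{LMP}.

\begin{lemma}\label{atoms}
Let $f\in L^p(\sigma;Y)$. There are functions $a_I$, $I\in\cD$, and numbers $c_P\ge0$ such that:
\begin{enumerate}
\item $a_I$ is supported in $I$, and $\int a_I\,d\sigma=0$ unless $I$ is a top cube;
\item $|a_I|\le c_P$ $\sigma$-a.e.\ on each child $P$ of $I$;
\item $u=\sum_Pc_P\chi_P$ satisfies $\|u\|_p\lesssim\|f\|_p$, and $f=\sum_Ia_I$.
\end{enumerate}
\end{lemma}

\begin{proof}
We ignore cubes of $\sigma$-measure zero. Let $\E_I$ be the $\sigma$-average over $I$, let $M$ be the associated dyadic maximal operator, and put $m_I=\max_{I'\supseteq I}\E_{I'}|f|$. Call $P$ a \emph{jump} if $m_P>2m_{\widehat P}$. For jumps $P$ set
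\[
j_P=(\E_Pf)\Big(\chi_P-\frac{\sigma(P)}{\sigma(\widehat P)}\chi_{\widehat P}\Big),
\]
which has mean zero. With sums taken over jumps, put
\[
u_1=\sum m_P\chi_P,\qquad u_2=\sum m_P\frac{\sigma(P)}{\sigma(\widehat P)}\chi_{\widehat P}.
\]
Then $u_1\le2Mf$, and $\int u_2\phi\,d\sigma\le\int u_1M\phi\,d\sigma$ for $\phi\ge0$. Hence $\|u_1\|_p+\|u_2\|_p\lesssim\|f\|_p$.

Let $F=f-\sum j_P$, and let $P$ be a child of $I$. With $P'$ running over jumps,
\[
\E_PF=\mathbf 1_{\{P\text{ is not a jump}\}}\E_Pf-\sum_{P'\supseteq I}\E_{P'}f+\sum_{\widehat{P'}\supseteq I}\frac{\sigma(P')}{\sigma(\widehat{P'})}\E_{P'}f .
\]
Therefore
\[
|\E_PF|\le B_I:=4m_I+\sum_{\widehat{P'}\supseteq I}m_{P'}\frac{\sigma(P')}{\sigma(\widehat{P'})}.
\]
The number $B_I$ does not decrease as $I$ shrinks, and $B_I\le4Mf+u_2$ on $I$.

Select all top cubes. If $S$ has been selected, select the maximal $S'\subsetneq S$ with $B_{S'}>2B_S$. For selected $S$ define
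\[
\alpha_S=F\chi_{S\setminus\bigcup S'}+\sum_{S'}(\E_{S'}F)\chi_{S'}-(\E_SF)\chi_S,
\]
omitting the last term when $S$ is a top cube. Put $\alpha_I=0$ for the other cubes.

We have $|\E_{S'}F|\le B_{\widehat{S'}}\le2B_S$. By martingale convergence, $|F|\le2B_S$ a.e.\ on $S\setminus\bigcup S'$. Also $|\E_SF|\le B_S$ if $S$ is not a top cube. Thus $|\alpha_S|\le3B_S\chi_S$. Geometric growth gives $\sum_SB_S\chi_S\le2(4Mf+u_2)$, and shows that almost every point lies in finitely many selected cubes. So $\sum_S\alpha_S$ telescopes to $F$.

Now take $a_I=\alpha_I+\sum_{\widehat P=I}j_P$. The majorants just found for $\alpha_I$ and $j_P$ are constant on the children of $I$. They define $c_P$, and $u\le3\sum_SB_S\chi_S+u_1+u_2$.
\end{proof}

\subsection{Sums of functions with mean zero}\label{sums}

Let finitely many functions $b_J\in L^{p'}(\omega;Z^*)$, $J\in\cD'$, be given, with $b_J$ supported in $J$ and $\int b_J\,d\omega=0$. For a collection $\cJ$ of these cubes put
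\[
G_\cJ=\Big(\sum_{J\in\cJ}|b_J|^\kappa\Big)^{1/\kappa},\qquad N(\cJ)=\|G_\cJ\|_{p'} .
\]
We take $\kappa=1$, with one exception that is needed only for Theorem \ref{T1}. In the \emph{Haar case} we have $n=1$, $Z=\R$, $p'\ge2$, each $b_J$ is constant on the children of $J$, and we take $\kappa=2$. In both cases
\begin{equation}\label{Nprops}
\Big\|\sum_{J\in\cJ}\pm b_J\Big\|_{p'}\lesssim N(\cJ),\qquad \sum_kN(\cJ_k)^{p'}\le N\Big(\bigcup_k\cJ_k\Big)^{p'}
\end{equation}
for disjoint collections $\cJ_k$. The first inequality is the triangle inequality or Burkholder's square function inequality \cite{Bur}. The second holds because $p'\ge\kappa$.

Let $e_J$ be the supremum of $|\langle\varphi,b_J\rangle|$ over all $\varphi$ with $\operatorname{Lip}_{\overline J}\varphi\le1$. Then $e_J\le\ell(J)\|b_J\|_{L^1(\omega)}$.

\begin{lemma}\label{packing}
If all cubes of $\cJ$ lie in a cube $W$, then $\sum_{J\in\cJ}e_J\lesssim\rho(W)^{1/p}N(\cJ)$.
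\end{lemma}

\begin{proof}
Fix $z\in\R^n$. Suppose that $\kappa=1$, and let $z_J\in\overline J$ be the point nearest to $z$ in each coordinate. Subtracting $\varphi(z_J)$ gives $e_J\le\int|x-z||b_J|\,d\omega$. Now sum in $J$ and use H\"older's inequality.

In the Haar case, $\langle\varphi,b_J\rangle$ is a fixed multiple of the difference of the $\omega$-averages of $\varphi$ over the two halves of $J$. This difference is largest for $\varphi(x)=x$, so $e_J=|\langle x-z,b_J\rangle|$. Hence $\sum e_J=\langle x-z,\sum\pm b_J\rangle$ for suitable signs, and \eqref{Nprops} applies.
\end{proof}

\subsection{A weak-type Poisson inequality}

\begin{lemma}\label{weakP}
Let $\cJ$ be a finite collection of cubes from one grid, and let $b_J$ be supported in $J$. If $\phi\ge0$ and $\Pi(J,\phi\sigma)\ge\lambda>0$ for all $J\in\cJ$, then
\[
\lambda\sum_{J\in\cJ}\ell(J)\|b_J\|_{L^1(\omega)}\lesssim A_p\|\phi\|_p\Big(\sum_{J\in\cJ}\|b_J\|_{p'}^{p'}\Big)^{1/p'}.
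\]
\end{lemma}

\begin{proof}
We have $\Pi(J,\phi\sigma)\lesssim\sum_{i\ge0}\ell(2^iJ)^{-n-1}\int_{2^iJ}\phi\,d\sigma$. So to each $J$ we can attach an $i\ge0$ with
\begin{equation}\label{pigeon}
\lambda2^{-i/2}\ell(2^iJ)^{n+1}\lesssim\int_{2^iJ}\phi\,d\sigma .
\end{equation}
Fix $i$ and consider only the cubes attached to it. Selecting greedily by size, we obtain disjoint cubes $R$ among the $2^iJ$, and a partition into collections $\cJ_R$, such that $J\subset3R$ and $\ell(J)\le2^{-i}\ell(R)$ for $J\in\cJ_R$.

Cubes of equal size are disjoint. Applying H\"older's inequality to each size and summing a geometric series, we get
\[
\sum_{J\in\cJ_R}\ell(J)\|b_J\|_{L^1(\omega)}\lesssim2^{-i}\ell(R)\,\omega(3R)^{1/p}\Big(\sum_{J\in\cJ_R}\|b_J\|_{p'}^{p'}\Big)^{1/p'}.
\]
By \eqref{pigeon}, $\lambda\ell(R)\lesssim2^{i/2}|R|^{-1}\sigma(R)^{1/p'}\|\chi_R\phi\|_p$. So the contribution of $\cJ_R$ is
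\[
\lesssim2^{-i/2}A_p\|\chi_R\phi\|_p\Big(\sum_{J\in\cJ_R}\|b_J\|_{p'}^{p'}\Big)^{1/p'}.
\]
Sum over $R$ by H\"older's inequality, and then over $i$.
\end{proof}

\begin{remark}\label{poissonremark}
Let $I_k$ be disjoint dyadic intervals and put $\nu_k=\sigma(I_k)|I_k|^{p'}$. Apply the lemma with $(\sigma,p)$ and $(\omega,p')$ interchanged, to the functions $|I_k|^{p'-1}\chi_{I_k}$. It shows that $g\mapsto(\Pi(I_k,|g|\omega))_k$ maps $L^{p'}(\omega)$ to $\ell^{p',\infty}(\nu)$ with norm $\lesssim A_p$. Kolmogorov's inequality and duality give
\[
\int\Big(\sum_k\frac{\nu_k}{(|I_k|+|y-x_{I_k}|)^2}\Big)^pd\omega(y)\lesssim A_p^p\sum_k\nu_k .
\]
This contains the Poisson condition of \cite{LSU}, for every $1<p<\infty$.
\end{remark}

\section{The proof of Theorem \ref{general}: Strong-type Inequalities}

\subsection{The Initial Construction}\label{initial}

Let $\|f\|_p=\|g\|_{p'}=1$. Lemma \ref{atoms} gives $f=\sum_{I\in\cD}a_I$, with numbers $c_P$ and majorant $u$. It also gives $g=\sum_{J\in\cD'}b_J$, with numbers $c'_P$ and majorant $v$. The first expansion depends only on $\xi$ and the second only on $\xi'$, and the constructions are measurable in these parameters. We have
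\begin{equation}\label{lp}
\sum_I\|a_I\|_p^p\lesssim1,\qquad \sum_J\|b_J\|_{p'}^{p'}\le\sum_P(c'_P)^{p'}\omega(P)\lesssim1 .
\end{equation}

Let $f_{\rm bad}$ and $g_{\rm bad}$ be the sums over bad cubes. Since $|f_{\rm bad}|^p\le u^{p-1}\sum_{I\text{ bad}}|a_I|$, the expectation of $\|f_{\rm bad}\|_p^p$ is $\lesssim2^{-r\gamma}$. The same holds for $\|g_{\rm bad}\|_{p'}^{p'}$.

For $\epsilon>0$, let $\Gamma_I$ be the set of points within $\epsilon\ell(I)$ of the boundary of a cube of $\cD'$ of side $2^{-r-1}\ell(I)$. For fixed $\xi$, a given point lies in $\Gamma_I$ with probability $\lesssim2^r\epsilon$. By Chebyshev's inequality we can fix the two grids so that
\begin{equation}\label{small}
\|f_{\rm bad}\|_p^p+\|g_{\rm bad}\|_{p'}^{p'}\lesssim2^{-r\gamma},\qquad \sum_I\|\chi_{\Gamma_I}a_I\|_p^p\lesssim2^r\epsilon .
\end{equation}

It remains to estimate $\sum\langle T(a_I\sigma),b_J\rangle$ over good $I$ and $J$. Since $\fN<\infty$ and the expansions converge in norm, we may let $I$ and $J$ range over finite sets of good cubes. For a child $P$ of such an $I$ put $h_P=\chi_Pa_I$. For all other $P\in\cD$ put $h_P=0$ and $c_P=0$.

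Call $(I,J)$ \emph{close} if $2^{-r}\le\ell(I)/\ell(J)\le2^r$ and $\dist(I,J)\le2\max\{\ell(I),\ell(J)\}$. Suppose that $(I,J)$ is not close and that $\ell(J)\le\ell(I)$. By goodness, for each child $P$ of $I$ either $J\Subset P$, or $(P,J)$ is \emph{separated}, meaning that
\begin{equation}\label{sep}
\ell(J)\le2\ell(P),\qquad\dist(J,P)\ge\max\{2\ell(J),\,\ell(J)^\gamma\ell(P)^{1-\gamma}\}.
\end{equation}
If $J$ is a top cube, then so is $I$, and the term vanishes because $\dist(I,J)>2L$. Thus $b_J$ has mean zero in all of these terms that matter. The pairs with $\ell(I)<\ell(J)$ are treated symmetrically, using $T^*$.

We are left with the close pairs, the separated pairs, and the \emph{nested form}
\begin{equation}\label{nestedform}
\mathsf B=\sum_J\sum_{P:\,J\Subset P}\langle T(h_P\sigma),b_J\rangle .
\end{equation}

\subsection{The Close and the Separated Pairs}\label{easy}

Let $(I,J)$ be close and let $P$ be a child of $J$. Split $a_I$ into its restrictions to $P$, to $\Gamma_I\setminus P$, and to the remaining set, whose distance from $P$ is at least $\epsilon\ell(I)$. Use $\fT_*$ on the first piece, $\fN$ on the second, and the size of $K$ on the third:
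\[
|\langle T(a_I\sigma),\chi_Pb_J\rangle|\le\big\{(\fT_*+C_{r,\epsilon}A_p)\|a_I\|_p+\fN\|\chi_{\Gamma_I}a_I\|_p\big\}\,c'_P\,\omega(P)^{1/p'}.
\]
Each cube belongs to at most $C_r$ close pairs. By \eqref{lp} and \eqref{small}, the close pairs contribute at most
\begin{equation}\label{close}
C_{r,\epsilon}(\fT_*+A_p)+C_r\,\epsilon^{1/p}\fN .
\end{equation}

Next consider the separated pairs. For part (1) of the theorem, fix $J$ and sum the relevant $h_P$. The sum is bounded by $u$, so \eqref{tailM} gives a total of at most $C\int v\,\cM(u\sigma)\,d\omega\lesssim\fM$.

For part (2), put $D=\ell(P)+\dist(J,P)$. By \eqref{tailLip}, \eqref{sep} and the choice of $\gamma$,
\[
|\langle T(h_P\sigma),b_J\rangle|\lesssim\frac{\ell(P)^{1/2}\ell(J)^{1/2}}{D^{n+1}}\|h_P\|_{L^1(\sigma)}\|b_J\|_{L^1(\omega)} .
\]
Fix $i\ge0$ and $j\ge-1$, and consider the pairs for which $d:=2^i\ell(P)=2^j\ell(J)$ satisfies $d\le D<2d$. For each value of $d$, tile $\R^n$ by cubes $R$ of side $d$. Each pair lies in $CR$ for some tile $R$, and each $P$ or $J$ lies in boundedly many $CR$. The cubes $P$ belonging to one $R$ are disjoint, and so are the cubes $J$. Hence these pairs contribute
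\[
\lesssim2^{-\frac{i+j}2}\sum_R\frac{\sigma(CR)^{1/p'}\omega(CR)^{1/p}}{|R|}\Big(\sum_{P}\|h_P\|_p^p\Big)^{\frac1p}\Big(\sum_{J}\|b_J\|_{p'}^{p'}\Big)^{\frac1{p'}},
\]
where the inner sums are over the cubes belonging to $R$. By H\"older's inequality and \eqref{lp}, this is $\lesssim2^{-(i+j)/2}A_p$. Summing in $i$ and $j$, the separated pairs contribute $\lesssim A_p$.

\subsection{The Analysis of the Nested Form: Part 1}

We prove the following estimate, in the notation of \S\ref{sums}.

\begin{proposition}\label{nested}
Let $|h_P|\le c_P\chi_P$ for $P\in\cD$, with finitely many $c_P$ nonzero, and let $u=\sum c_P\chi_P$. Let $J$ range over a finite collection $\cJ$ of good cubes. Then the form \eqref{nestedform} satisfies
\begin{align*}
|\mathsf B|&\lesssim(\fT+\fM)\|u\|_pN(\cJ)&&\text{if }\kappa=1,\\
|\mathsf B|&\lesssim(\fT+A_p+\fE)\|u\|_pN(\cJ)&&\text{if }\delta(t)=t,\text{ for either value of }\kappa .
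\end{align*}
\end{proposition}

Put $U_P=\sum_{P'\supseteq P}c_{P'}$. We define a finite collection $\cS\subset\cD$ of stopping cubes. It contains the maximal cubes with $c_P>0$ and, together with any $S$, the maximal $P\subsetneq S$ with $U_P>2U_S$. Since $U_S\le u$ on $S$, geometric growth gives
\begin{equation}\label{quasi}
\sum_{S\in\cS}U_S^p\,\sigma(S)\lesssim\|u\|_p^p .
\end{equation}
If $c_P>0$, let $\pi P$ be the smallest stopping cube containing $P$. Then, at every point,
\begin{equation}\label{corona}
\sum_{\pi P=S}c_P\chi_P\le2U_S\chi_S .
\end{equation}

Let $S(J)$ be the smallest $S\in\cS$ with $J\Subset S$. If there is none, then $J$ contributes nothing and we discard it. Let $\cJ_S=\{J:S(J)=S\}$. For $J\in\cJ_S$,
\[
\sum_{P:\,J\Subset P}h_P=\sum_{\pi P=S,\ J\Subset P}h_P+\chi_S\sum_{P\supsetneq S}h_P+\chi_{S^c}\sum_{P\supsetneq S}h_P .
\]
Accordingly $\mathsf B=\mathrm I+\mathrm{II}+\mathrm{III}$.

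In $\mathrm I$ we test on each $P$ separately. By \eqref{Nprops}, H\"older's inequality with weights $c_P$, and \eqref{corona},
\begin{align*}
|\mathrm I|&\lesssim\fT\sum_S\sum_{\pi P=S}c_P\,\sigma(P)^{1/p}\Big(\int_PG_{\cJ_S}^{p'}d\omega\Big)^{1/p'}\\
&\le\fT\sum_S\Big(\sum_{\pi P=S}c_P\sigma(P)\Big)^{1/p}\Big(\int\sum_{\pi P=S}c_P\chi_P\,G_{\cJ_S}^{p'}\,d\omega\Big)^{1/p'}\\
&\le2\fT\sum_SU_S\,\sigma(S)^{1/p}N(\cJ_S).
\end{align*}
The function in $\mathrm{II}$ depends only on $S$ and is bounded by $U_S\chi_S$. Testing on $S$ gives the same bound for $\mathrm{II}$. By \eqref{Nprops} and \eqref{quasi},
\[
|\mathrm I|+|\mathrm{II}|\lesssim\fT\|u\|_pN(\cJ).
\]

The function in $\mathrm{III}$ is bounded by $u$ and vanishes within distance $2\ell(J)$ of $J$. If $\kappa=1$, then \eqref{tailM} gives $|\mathrm{III}|\lesssim\int G_\cJ\,\cM(u\sigma)\,d\omega$. This proves the first estimate of the proposition.

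\subsection{The Analysis of the Nested Form: Part 2}

Assume now that $\delta(t)=t$. We must show that
\begin{equation}\label{FE}
|\mathrm{III}|\lesssim(A_p+\fE)\|u\|_pN(\cJ).
\end{equation}
For $S\in\cS$ not maximal, let $S^+$ be the smallest stopping cube strictly containing $S$. Define
\[
w_S=\sum_{S'\supseteq S}U_{(S')^+}\chi_{(S')^+\setminus S'},\qquad t_S(x)=U_{S^+}\int_{S^+\setminus S}\frac{d\sigma(y)}{|x-y|^{n+1}},
\]
where $S'$ runs over nonmaximal stopping cubes. For maximal $S$ put $w_S=0$ and $t_S=0$. Let
\[
s_S(x)=\sum_{S'\supseteq S}t_{S'}(x)=\int\frac{w_S(y)\,d\sigma(y)}{|x-y|^{n+1}} .
\]

Suppose that $y\in(S')^+\setminus S'$ with $S'\supseteq S$. Any $P\supsetneq S$ that contains $y$ strictly contains $S'$, and $U_{\widehat{S'}}\le2U_{(S')^+}$. Outside the maximal stopping cube containing $S$, the $h_P$ with $P\supsetneq S$ vanish. Hence $\chi_{S^c}\sum_{P\supsetneq S}|h_P|\le2w_S$, and \eqref{tailLip} yields
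\[
|\mathrm{III}|\lesssim\sum_Je_Js_J,\qquad s_J:=s_{S(J)}(x_J).
\]
Put $\theta_J=\max_{S\supseteq S(J)}t_S(x_J)$. We discard the cubes with $s_J=0$ and divide the others into two classes.

\subsubsection{One generation dominates}

Consider the $J$ with $s_J\le8\cdot3^n\theta_J$. Choose a stopping cube $S\supseteq S(J)$ attaining $\theta_J$. Since $3J\subset S$, the cube $J$ lies in a maximal $W\in\cD'$ with $3W\subset S$. Let $\cJ_{S,W}$ be the collection of those $J$ which are assigned to $(S,W)$ in this way. For them,
\[
s_J\lesssim t_S(x_J)\lesssim U_{S^+}\Pi(W,\chi_{S^+}\sigma).
\]
By Lemma \ref{packing}, this class contributes
\[
\lesssim\sum_{S,W}U_{S^+}\Pi(W,\chi_{S^+}\sigma)\,\rho(W)^{1/p}N(\cJ_{S,W}).
\]
For a fixed value of $S^+$, the cubes $W$ that occur are pairwise disjoint subcubes of $S^+$. H\"older's inequality, \eqref{energy}, \eqref{quasi} and \eqref{Nprops} bound the sum by $C\fE\|u\|_pN(\cJ)$.

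\subsubsection{Many generations contribute}

Consider the $J$ with $s_J>8\cdot3^n\theta_J$. To each $S\in\cS$ we attach the number
\[
\Lambda_S=\int_{(3S)^c}\frac{w_S(y)\,d\sigma(y)}{|x_S-y|^{n+1}},
\]
which does not depend on $J$. We claim that for $S\supseteq S(J)$,
\begin{equation}\label{levels}
\Lambda_S\lesssim s_S(x_J)\le C\Lambda_S+3^n\theta_J .
\end{equation}
Indeed, $|x_J-y|\approx|x_S-y|$ for $y\notin3S$. The sets $(S')^+\setminus S'$ with $S'\supseteq S$ are disjoint, and each is a union of cubes of $\cD$ of side $\ell(S)$. So at most $3^n$ of them meet $3S$, and each of these contributes at most $\theta_J$ to $s_S(x_J)$. This proves \eqref{levels}.

Let $S_0\supset S_1\supset\dots\supset S_k=S(J)$ be all the stopping cubes containing $S(J)$. The numbers $s_{S_i}(x_J)$ increase from $0$ to $s_J$ in steps smaller than $s_J/8$. Let $i_0$ be the first index at which they reach $s_J/2$. Since $3^n\theta_J<s_J/8$, \eqref{levels} gives
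\begin{equation}\label{manygen}
\Lambda_{S_i}\approx s_J\quad\text{for }i\ge i_0,\qquad\text{and}\qquad\sum_{i>i_0}t_{S_i}(x_J)\ge\tfrac38s_J .
\end{equation}

For $m\in\mathbb Z$ and a sufficiently large dimensional constant $C'$, let
\[
\phi_m=\max\big\{U_S\chi_S:\ S\in\cS,\ 2^m/C'\le\Lambda_S\le C'2^m\big\},
\]
with $\phi_m=0$ if there is no such $S$. Each $S$ occurs for boundedly many $m$. By \eqref{quasi},
\[
\sum_m\|\phi_m\|_p^p\lesssim\|u\|_p^p .
\]

Let $\cJ^m$ consist of the cubes of the present class with $2^m\le s_J<2^{m+1}$, and let $J\in\cJ^m$. By \eqref{manygen}, for $i>i_0$ we have $\phi_m\ge U_{S_{i-1}}$ on $S_{i-1}\setminus S_i$. These sets are disjoint and lie at distance at least $2\ell(J)$ from $J$. So the second part of \eqref{manygen} gives $\Pi(J,\phi_m\sigma)\gtrsim2^m$. By Lemma \ref{weakP} and \eqref{Nprops},
\[
\sum_m\sum_{J\in\cJ^m}e_Js_J\lesssim A_p\sum_m\|\phi_m\|_pN(\cJ^m)\lesssim A_p\|u\|_pN(\cJ).
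\]
This completes the proof of \eqref{FE} and of Proposition \ref{nested}.

\subsection{Conclusion}

Let $\mathfrak K$ be the right side of the estimate claimed in part (1) or (2) of Theorem \ref{general}. We have $N(\cJ)\le\|v\|_{p'}\lesssim1$. Combining \eqref{small}, \S\ref{easy}, Proposition \ref{nested} and their duals, we obtain
\[
|\langle T(f\sigma),g\rangle|\le C_{r,\epsilon}\mathfrak K+\big(C2^{-r\gamma/\max\{p,p'\}}+C_r\epsilon^{1/p}\big)\fN .
\]
Choose $r$, and then $\epsilon$, so that the coefficient of $\fN$ is at most $\frac12$. Taking the supremum over $f$ and $g$, and using $\fN<\infty$, we get $\fN\lesssim\mathfrak K$. \qed

\section{The proofs of Theorems \ref{main} and \ref{T1} on the Hilbert transform}

From now on $n=1$ and $\delta(t)=t$, and functions are real valued. We write $\fN(T)$, $\fT(T)$ and $\fT_*(T)$ to indicate the operator. For $T=H$ these are suprema over $\varepsilon$ and $R$.

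\subsection{Necessity of the $A_p$ and energy conditions}

Both lemmas below adapt known arguments; compare \cite{LSU,LSUenergy}.

\begin{lemma}\label{necAp}
If $\sigma$ and $\omega$ have no common point masses, then $A_p\lesssim\mathfrak W$, where $\mathfrak W\le\fN(H)$ is the norm of $H(\cdot\,\sigma)$ from $L^p(\sigma)$ to $L^{p,\infty}(\omega)$.
\end{lemma}

\begin{proof}
Let $E,F\subset Q$ be disjoint intervals, and let $R>|Q|$. On $F$, the function $|H_{\varepsilon,R}(\chi_E\sigma)|$ increases as $\varepsilon\downarrow0$ to a limit which is at least $\sigma(E)/|Q|$. Hence $\sigma(E)^{1/p'}\omega(F)^{1/p}\lesssim\mathfrak W|Q|$.

Choose $a$ so that $Q\cap(-\infty,a]$ and $Q\cap[a,\infty)$ each carry at least half of $\sigma(Q)$. Taking these sets for $E$ gives the required bound for $\omega(Q\setminus\{a\})$. If $a\in Q$ and $\omega(\{a\})>0$, then $\sigma(\{a\})=0$, and we also take $E=Q\cap(-\infty,a)$ and $F=\{a\}$.
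\end{proof}

\begin{lemma}\label{necE}
If $\int_Q|H(\chi_Q\sigma)|^pd\omega\le C_0^p\sigma(Q)$ for all intervals $Q$, then $\fE\lesssim A_p+C_0$. The dual statement holds for $\fE_*$.
\end{lemma}

\begin{proof}
Let $W\subset Q$ with $\omega(W)>0$. First,
\[
\rho(W)\Pi(W,\chi_W\sigma)^p\le|W|^{-p}\omega(W)\sigma(W)^p\le A_p^p\,\sigma(W).
\]
Next let $\nu=\chi_{Q\setminus W}\sigma$ and $R>|Q|$. For $x<x'$ in $W$,
\[
\lim_{\varepsilon\to0}\big(H_{\varepsilon,R}\nu(x)-H_{\varepsilon,R}\nu(x')\big)=\int\frac{(x'-x)\,d\nu(y)}{(x-y)(x'-y)}\ge(x'-x)\,\Pi(W,\nu).
\]
If $x$ is the left endpoint of $W$, the limit exists in $[0,\infty]$ by monotone convergence. We have $\omega(W)\rho(W)\le\iint_{W\times W}|x-x'|^pd\omega\,d\omega$, so Fatou's lemma gives
\[
\rho(W)\Pi(W,\nu)^p\lesssim\liminf_{\varepsilon\to0}\int_W\big(|H_{\varepsilon,R}(\chi_Q\sigma)|^p+|H_{\varepsilon,R}(\chi_W\sigma)|^p\big)\,d\omega .
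\]
Sum both estimates over disjoint $W\subset Q$, and test on $Q$ and on each $W$.
\end{proof}

\subsection{A two weight Cotlar inequality}

The next proof is modeled on the one-measure argument in \cite{NTVcotlar}.

\begin{lemma}\label{cotlar}
We have $\fT_*(H_\flat)\le\fT_*(H_\natural)\lesssim\fN(H)+A_p$.
\end{lemma}

\begin{proof}
Let $f\in L^p(\sigma)$ have compact support. By Kolmogorov's inequality it suffices to prove that
\[
\|H_\natural(f\sigma)\|_{L^{p,\infty}(\omega)}\lesssim(\fN(H)+A_p)\|f\|_p .
\]
Let $M_\omega$ be the centered maximal operator with respect to $\omega$. Put
\[
\Phi(x)=\sup_B\Big(\frac1{\omega(B)}\int_B|f|^pd\sigma\Big)^{1/p},
\]
where $B$ runs over open intervals centered at $x$. The Besicovitch covering lemma gives $\|\Phi\|_{L^{p,\infty}(\omega)}\lesssim\|f\|_p$, and H\"older's inequality gives $\cM(f\sigma)\lesssim A_p\Phi$.

Let $H^t\nu(x)=\int_{|x-y|\ge t}(x-y)^{-1}d\nu(y)$, so that $H_\natural\nu\le2\sup_t|H^t\nu|+C\cM\nu$. Let $H_\varepsilon=\lim_{R\to\infty}H_{\varepsilon,R}$, which has norm at most $\fN(H)$. We claim that for $\omega$-a.e.\ $x$ and all $t\ge\varepsilon$,
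\begin{equation}\label{cot}
|H^t(f\sigma)(x)|\lesssim M_\omega\big(H_\varepsilon(f\sigma)\big)(x)+(\fN(H)+A_p)\Phi(x).
\end{equation}
The weak-type bound follows on letting $\varepsilon\downarrow0$.

For $\omega$-a.e.\ $x$ we have $\liminf_{s\to0}\omega((x-s,x+s))/s>0$. Fix such an $x$, and let $B_j=(x-3^{-j}t,x+3^{-j}t)$. There is then a least $k\ge1$ with $\omega(B_{k-1})\le9^p\omega(B_k)$. For $0\le j\le k-1$ we have $\omega(B_j)\le9^{-pj}\omega(B_0)$, and so
\[
\frac1{|B_j|}\int_{B_j}|f|\,d\sigma\le\frac{3^j}{|B_0|}\sigma(B_0)^{1/p'}\omega(B_j)^{1/p}\Phi(x)\lesssim3^{-j}A_p\Phi(x).
\]
Summing in $j$, we see that $H^t(f\sigma)(x)$ differs from $H_\varepsilon(\chi_{B_{k-1}^c}f\sigma)(x)$ by at most $CA_p\Phi(x)$.

By the smoothness of the kernel, moving the point of evaluation from $x$ to any $x'\in B_k$ costs at most $C\cM(f\sigma)(x)$. Hence
\[
|H^t(f\sigma)(x)|\le|H_\varepsilon(f\sigma)(x')|+|H_\varepsilon(\chi_{B_{k-1}}f\sigma)(x')|+CA_p\Phi(x).
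\]
Average over $x'\in B_k$ with respect to $\omega$. The average of the middle term is at most
\[
\fN(H)\,\omega(B_k)^{-1/p}\|\chi_{B_{k-1}}f\|_p\le9\,\fN(H)\Phi(x).
\]
This proves \eqref{cot}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Assume \eqref{norm}. Then $C_1\le\fN(T)$, and $C_2\le\fN(H)\le\fN(T)$ by duality. Lemma \ref{necAp} gives $A_p\lesssim\fN(T)$.

Conversely, let $\mathfrak K=A_p+C_1+C_2$ be finite. Inner regularity and Fatou's lemma extend \eqref{forward} and \eqref{backward} to Borel sets $E\subset Q$. If $0\le h\le\chi_Q$, then $h=\int_0^1\chi_{\{h>t\}}dt$. So Minkowski's inequality gives
\[
\fT(H)\le\fT(T)\le2C_1,\qquad\fT_*(H)\le2C_2 .
\]
By Lemma \ref{necE}, $\fE+\fE_*\lesssim\mathfrak K$. Part (2) of Theorem \ref{general}, applied to each single truncation, gives $\fN(H)\lesssim\mathfrak K$.

If $T$ is $H_\flat$ or $H_\natural$, Lemma \ref{cotlar} now gives $\fT_*(T)\lesssim\mathfrak K$. A second application of part (2) of Theorem \ref{general} yields $\fN(T)\lesssim\mathfrak K$. \qed

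\begin{proof}[Proof of Corollary \ref{weakstrong}]
By Kolmogorov's inequality and duality, the two weak-type bounds imply \eqref{backward} and \eqref{forward} for $H$. By Lemma \ref{necAp} they imply $A_p<\infty$. So Theorem \ref{main} applies. The converse follows by duality.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}

Clearly (1) implies (3), and (3) implies (2) by Lemmas \ref{necAp} and \ref{cotlar}.

For $p=2$, the theorem of \cite{LSSU,Lac} states that, in the absence of common point masses, $H$ satisfies \eqref{norm} if and only if $\sup_Q\mathsf P(Q,\sigma)\mathsf P(Q,\omega)<\infty$ and \eqref{forward}, \eqref{backward} hold for $H$ with $E=Q$. It is stated there for sharp truncations. These differ from ours by single-scale averages, which are bounded when $A_2<\infty$. Since \eqref{Qtest} implies the forward condition for $H$, statements (3) and (4) are equivalent.

It remains to show that (2) implies (1). We first control the maximal function, as in \cite{LSU}. The kernel of $H_{s/4,s,8s}-H_{4s,s,8s}$ is nonnegative, and is at least $1/(2s)$ when $s/4\le x-y\le2s$. Reflecting, and summing over dyadic $s$, we get $\cM\nu(x)\lesssim H_\natural\nu(x)$ whenever $\nu\ge0$ and $\nu(\{x\})=0$. As there are no common point masses, \eqref{Qtest} gives
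\[
\int_Q\cM(\chi_Q\sigma)^pd\omega\le C\sigma(Q).
\]
By Sawyer's theorem (\cite{Saw1}; see \cite{LSU} for general measures), this condition implies $\fM<\infty$. Hence $A_p<\infty$. Also $\fT_*<\infty$ by \eqref{dtc}, and so $\fE_*<\infty$ by Lemma \ref{necE}.

We now repeat Section 3 for the linear operator $T$ of \S\ref{linear}, with $Y=\R$. We expand $g$ in atoms as before, but we expand $f$ in martingale differences:
\[
a_I=\sum_{\widehat P=I}d_P\chi_P,\qquad d_P=\E_Pf-\E_If .
\]
Here $\E_If$ is omitted if $I$ is a top interval, and $d_P=0$ if $\sigma(P)=0$.

By Burkholder's inequality the series converges unconditionally in $L^p(\sigma)$, and $F=(\sum a_I^2)^{1/2}$ satisfies $\|F\|_p\lesssim1$. Since $p\ge2$, \eqref{lp} still holds. Moreover
\[
\|f_{\rm bad}\|_p^p\lesssim\int F^{p-2}\sum_{I\text{ bad}}a_I^2\,d\sigma,
\]
so we can again arrange \eqref{small}.

The estimate for close pairs, and the estimate for separated pairs when $\delta(t)=t$, use only \eqref{lp}, \eqref{small}, and the supports and mean values of the $a_I$. They are therefore unchanged. The dual nested form, in which the $a_I$ are the smaller functions, is $\lesssim\fT_*+A_p+\fE_*$. This is the Haar case of Proposition \ref{nested}, applied to $T^*$ with $(\sigma,p)$ and $(\omega,p')$ interchanged.

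Only the form $\mathsf B$ of \eqref{nestedform} is left. Put $d_P=0$ unless $\widehat P$ is one of the finitely many good intervals retained in \S\ref{initial}. Let
\[
\beta_P=\sum_{P'\supseteq P}d_{P'},\qquad\beta^*=\sup_P|\beta_P|\chi_P .
\]
Then $\beta^*$ is dominated $\sigma$-a.e.\ by the dyadic $\sigma$-maximal function of the sum of the retained $a_I$. Thus $\|\beta^*\|_p\lesssim1$.

Let $\cS$ contain the maximal intervals with $\beta_P\ne0$ and, together with any $S$, the maximal $P\subsetneq S$ with $|\beta_P|>2|\beta_S|$. As in \eqref{quasi}, $\sum_S|\beta_S|^p\sigma(S)\lesssim1$. Define $S(J)$ and $\cJ_S$ as before. Intervals $J$ for which $S(J)$ does not exist again contribute nothing.

For $J\in\cJ_S$, let $P_J$ be the smallest $P$ with $J\Subset P$. Then $|\beta_{P_J}|\le2|\beta_S|$, and
\[
\sum_{P:\,J\Subset P}d_P\chi_P=\beta_{P_J}\chi_S+\varrho_J,
\]
where $\varrho_J$ vanishes on $P_J$ and $|\varrho_J|\le3\beta^*$. We use \eqref{tailM} for $\varrho_J$ and obtain, with $\kappa=1$,
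\[
|\mathsf B|\lesssim\sum_S|\beta_S|\,\|\chi_ST(\chi_S\sigma)\|_{L^p(\omega)}N(\cJ_S)+\int v\,\cM(\beta^*\sigma)\,d\omega .
\]
By \eqref{Qtest}, \eqref{Nprops} and $\fM<\infty$, this is bounded independently of $f$, $g$ and the finite family of truncations. The absorption argument at the end of Section 3 completes the proof. \qed

\end{document}
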